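\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand\F{\mathbb{F}}
\newcommand\K{\mathbb{K}}
\newcommand\bbT{\mathbb{T}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fd{\mathfrak{d}}
\newcommand\VI{\mathrm{VI}}
\newcommand\VIC{\mathrm{VIC}}
\newcommand\SI{\mathrm{SI}}
\newcommand\GL{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
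\newtheorem{example}[theo]{Example}

\begin{document}

\title[Finite classical groups at infinity]{Representations of finite classical groups at infinity in defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the direct limit of the general linear, unitary, symplectic or orthogonal groups over a finite field of characteristic $p$. Let $\bbT_G$ be the category of representations of $G$ in characteristic $p$ that satisfy the large annihilator condition. Its finitely generated objects usually have infinite length.

In this paper, we determine the Krull filtration of $\bbT_G$ and classify its simple objects. We prove that the $n$th layer of the filtration is equivalent to a category of modules of tensor fields on the Grassmannian of $n$-dimensional subspaces. In particular, the permutation module on the embeddings of an $n$-dimensional space has Krull dimension $n$. We show that the simple objects are highest weight modules generated by explicit products of minors, and that they are parameterized by restricted partitions, or by pairs of these in the linear case. As a corollary, we compute the Krull dimension of $\VI$-modules in defining characteristic, which was left open by Nagpal, and that of $\VIC$-modules and $\SI$-modules.
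\end{abstract}

\maketitle \thispagestyle{empty}

%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%

The representations of the finite classical groups of all ranks can be studied at once by means of functor categories. For the general linear groups one obtains $\VI$-modules and $\VIC$-modules, and for the symplectic groups one obtains $\SI$-modules \cite{PS17}. Modulo torsion, such a module is a representation of the union $G$ of the finite groups in which every vector is fixed by the pointwise stabilizer of a finite-dimensional subspace. Representations with this property are often called smooth, and the property is the group form of the large annihilator condition of Dan-Cohen, Penkov and Serganova \cite{DPS16}. Putman and Sam \cite{PS17} and Sam and Snowden \cite{SS17} proved noetherianity theorems for these functor categories over any field. When the characteristic of the coefficients differs from that of the finite field, Nagpal proved that finitely generated $\VI$-modules have finite length modulo torsion, and he classified the simple objects \cite{Nag19, Nag21}.

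In defining characteristic, the permutation module on the nonzero vectors already has infinite length, and so the first invariant to compute is the Krull dimension. For $\VI$-modules this problem is left open in the introduction of \cite{Nag19}. It is a case of the general problem raised in \cite[Section~11.1]{SS17}. The closest earlier work concerns the monoid of all matrices, that is, functors on all linear maps. The simple functors are described in \cite{Kuh94}. Their Krull filtration is the subject of the strong artinian conjecture of Powell, which Djament made precise using functors on Grassmannians \cite{Pow98a, Pow98b, Dja07}. Over $\F_2$, Powell and Djament proved simplicity theorems for such functors, and they determined the structure of the standard projectives of rank two and three \cite{Pow98a, Pow98b, Dja07, Dja09}. Results for the monoid do not imply results for the group, because a module has more submodules over the group. Moreover, in the presence of a form, the monoid of all matrices does not act on the modules in question.

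In this paper, we solve the problem for all four families of classical groups and over every finite field. We attach to each vector of a module in $\bbT_G$ an integer, called its level, which is defined by explicit difference equations. We prove that the Krull filtration of $\bbT_G$ is the filtration by level, and that its $n$th layer is equivalent to a locally finite category of modules of tensor fields on a Grassmannian (Theorems~\ref{theo:layers} and~\ref{theo:krull}). We then classify the simple objects of $\bbT_G$ and realize each of them as the span of the translates of a product of minors (Theorem~\ref{theo:simples}). It follows that the principal projective $\VI$-module generated in dimension $n$ has Krull dimension $n+1$, or $n$ modulo torsion. The corresponding numbers for $\VIC$ and $\SI$ are given in Corollary~\ref{cor:VI}.

One step in the proof of Proposition~\ref{prop:invariants} comes from the work of Calixto and Hoyt on the Lie superalgebra $W(\infty)$ \cite{CH22}. They impose the large annihilator condition, and they use the fact that the enveloping algebra of $W(\infty)^{-1}$ is a Grassmann algebra to obtain an invariant vector as a longest nonzero product. They realize the simple modules inside modules of tensor fields, which they compare with coinduced modules by evaluating at the origin. In characteristic $p$, the group algebra of a group of translations is a truncated polynomial algebra, and for $p=2$ it is a Grassmann algebra. Each of these steps then has a counterpart (Proposition~\ref{prop:invariants}, Definition~\ref{def:fields} and Proposition~\ref{prop:lower}), although no theorem of \cite{CH22} is used. The new difficulty is that a longest nonzero product need not exist, and the level measures this failure. The functor $\omega$ and the form of Theorem~\ref{theo:layers} are modeled on Djament's conjecture, and Proposition~\ref{prop:submodules} is a group analog of the simplicity theorems of Powell and Djament.

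We end the introduction with some questions that we do not answer.
\begin{enumerate}
\item What are the extension groups between the simple objects of $\bbT_G$?
\item Can the injective hulls of these simple objects be described explicitly?
\item Does the same description of the Krull filtration hold for classical groups over $\mathbb{Z}/p^m\mathbb{Z}$?
\end{enumerate}

%%%%%%%%%%%%%%%%
\section{The classical groups at infinity}\label{sec:groups}
%%%%%%%%%%%%%%%%

\subsection*{Notation:} Let $q$ be a power of a prime $p$. All representations are over an algebraically closed field $k$ of characteristic $p$. We often use the following facts about a $p$-group of order $r$: the $r$th power of the augmentation ideal of its group algebra is zero, and every nonzero module has a nonzero fixed vector. For quotient categories and localizing subcategories we refer to \cite{Gab62}.

\subsection{Construction of the groups}
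We fix one column of the following table.
\[
\begin{array}{c|cccc}
\text{type} & \text{linear} & \text{unitary} & \text{symplectic} & \text{orthogonal}\\ \hline
\K & \F_q\times\F_q & \F_{q^2} & \F_q & \F_q\\
\text{form} & \text{hermitian} & \text{hermitian} & \text{alternating} & \text{quadratic}\\
G(d) & \GL_{2d}(q) & \mathrm{U}_{2d}(q) & \mathrm{Sp}_{2d}(q) & \mathrm{SO}^+_{2d}(q)
\end{array}
\]
Let $V$ be the free $\K$-module with basis $\{e_i,e_{-i}\}_{i\geq 1}$. We equip it with the form of the given type for which $V$ is the orthogonal sum of the hyperbolic planes $H_i:=\K e_i\oplus\K e_{-i}$. The associated pairing $\langle\cdot,\cdot\rangle$ is linear in the first variable, and $\langle e_i,e_{-i}\rangle=1$. Set $V_d:=H_1\oplus\cdots\oplus H_d$. Then $G(d)$ is the isometry group of $V_d$, except that in the orthogonal type we take the $\F_q$-points of the identity component. We define
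\[
G:=\bigcup_{d\geq 1} G(d).
\]
In the linear type, the involution of $\K$ exchanges the two factors. Thus $V=V^+\oplus V^-$ is a sum of two $\F_q$-spaces in duality, namely the natural and the conatural module of $G=\GL_\infty(q)$.

All linear maps are $\K$-linear. A \emph{subspace} is a finite $\K$-submodule of $V$, and $\dim$ denotes length over the semisimple ring $\K$. A subspace is \emph{totally isotropic} if the form vanishes on it. For a subspace $W$, let $G_W$ be its pointwise stabilizer in $G$, and let $\Emb(W)$ be the set of injective linear maps $W\to V$ that preserve the form. The inclusion is denoted by $\iota$. We need three standard facts.
\begin{enumerate}[(W1)]
\item Every element of $\Emb(W)$ is the restriction of an element of $G$.
\item Every finite $\K$-module with a possibly degenerate form of the given type embeds in $V_c^\perp$, for every $c$.
\item For every subspace $B$ there is a totally isotropic subspace $L$ with $V=B\oplus L^\perp$.
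\end{enumerate}
The first is Witt's theorem \cite[Chapter~7]{Tay92}. It is elementary linear algebra in the linear type, and in the orthogonal type one corrects the extension, if necessary, by a reflection of a distant plane $H_i$. For the other two, embed $B$ in the hyperbolic space $B\oplus B^*$ as the graph of a map $B\to B^*$, take $L=B^*$, and use (W1).

\subsection{Modules over finite reductive groups and symmetric groups}
We recall two published results. The first is only used in Sections~\ref{sec:simples} and~\ref{sec:VI}.

Let $H$ be the group of $\F_q$-points of a connected reductive group. Fix a Borel subgroup $\mathsf{B}$ of $H$ with unipotent radical $U_H$, and let $U_H^-$ be the unipotent radical of an opposite Borel subgroup. For a parabolic subgroup $P\supseteq\mathsf{B}$ and a character $\chi:P\to k^\times$, define $\xi_{P,\chi}:H\to k$ by
\[
\xi_{P,\chi}(ux):=\chi(x)\quad (u\in U_H^-,\ x\in P),\qquad \xi_{P,\chi}:=0 \text{ outside } U_H^-P.
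\]
Let $L(P,\chi)$ be the span of the right translates of this function. Parts (1) and (2) below are from \cite{Cur70, CL76}, and part (3) is from \cite{Smi82, Cab84}.

\begin{theo}[Curtis, Richen, Carter, Lusztig, Smith, Cabanes]\label{th:finite}\leavevmode
\begin{enumerate}[(1)]
\item The modules $L(P,\chi)$ form a complete irredundant list of the simple $kH$-modules.
\item The $U_H$-fixed vectors of $L(P,\chi)$ are the multiples of $\xi_{P,\chi}$, and the stabilizer of this line is $P$.
\item If $Q\supseteq\mathsf{B}$ is a parabolic subgroup with unipotent radical $U_Q$, then $L(P,\chi)^{U_Q}$ is a simple $kQ$-module.
\end{enumerate}
\end{theo}

The next result is the finite length theorem for equality atoms from \cite{BKM21}.

\begin{theo}[Boja\'nczyk, Klin, Moerman]\label{th:sym}
For every $m\geq 0$, the permutation module of the infinite symmetric group on $m$-tuples of distinct points has finite length, over any field.
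\end{theo}

It makes no difference here whether one uses all permutations or only the finitary ones, since the submodules are the same.

%%%%%%%%%%%%%%%%
\section{The category $\bbT_G$}\label{sec:category}
%%%%%%%%%%%%%%%%

In this section, we define the category $\bbT_G$ and its filtration by level.

\begin{defin}
A subspace $W$ \emph{supports} a vector $x$ of a $G$-module if $G_W$ fixes $x$. A $G$-module satisfies the \emph{large annihilator condition} if each of its vectors is supported by some subspace. The category of such modules is denoted by $\bbT_G$.
\end{defin}

Then $\bbT_G$ is closed under subquotients and direct sums. It is a Grothendieck category, generated by the permutation modules $P_W:=k[\Emb(W)]=k[G/G_W]$. If $W$ supports $x$ and $f\in\Emb(W)$, then we set $f\cdot x:=gx$, where $g\in G$ is any extension of $f$. This vector is supported by $f(W)$.

\subsection{Translations}
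We call a subspace $E$ \emph{fresh} for $W$ if it is totally isotropic, orthogonal to $W$, and satisfies $E\cap W=0$. Consider the commutative group algebra
\[
R_W(E):=k[\Hom(W,E)],\qquad [\varphi][\psi]=[\varphi+\psi].
\]
If $f\in\Emb(W)$ and $E$ is fresh for $f(W)$, then $f+\varphi\in\Emb(W)$ for all $\varphi\in\Hom(W,E)$, and $E$ is also fresh for $(f+\varphi)(W)$. For $x$ supported by $W$ and $\rho=\sum c_\varphi[\varphi]\in R_W(E)$, we set
\[
\rho*_f x:=\sum c_\varphi\,(f+\varphi)\cdot x,\qquad \rho*x:=\rho*_\iota x .
\]
The following rules are immediate:
\begin{equation}\label{eq:rules}
g(\rho*_fx)=(g\rho)*_{gf}x,\qquad ([\varphi]\rho)*_fx=\rho*_{f+\varphi}x,\qquad \rho'*(f\cdot x)=(f^*\rho')*_fx.
\end{equation}
In the last one, $f(W)\subseteq W'$, the subspace $E$ is fresh for $W'$, and $f^*:R_{W'}(E)\to R_W(E)$ is the algebra homomorphism $[\psi]\mapsto[\psi f]$.

For $B\subseteq W$, let $I_B(E)\subseteq R_W(E)$ be the ideal generated by the elements $[\varphi]-1$ with $\varphi|_B=0$. We omit $E$ from statements that hold for all $E$. Since $\K$ is semisimple, we have
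\begin{equation}\label{eq:ideals}
I_W=0,\qquad I_B+I_C=I_{B\cap C},\qquad f^*I_{C'}=I_{f^{-1}(C')}\quad (C'\subseteq W').
\end{equation}
Let $\fb$ be obtained from the ideals $I_B$ by sums and products. We say that $\fb$ \emph{kills} $x$ if $\fb(E)*x=0$ for every $E$ that is fresh for $W$. By (W1) and \eqref{eq:rules}, we then have $\fb(E)*_fx=0$ for every $f\in\Emb(W)$ and every $E$ that is fresh for $f(W)$.

A \emph{cube of type} $(B_1,\ldots,B_s)$ is a product $\prod_{i=1}^s([\varphi_i]-1)$ with $\varphi_i|_{B_i}=0$. It is \emph{generic} if $\ker\varphi_i=B_i$ for all $i$ and the sum of the images $\varphi_i(W)$ is direct.

\begin{lem}\label{lem:generic}
Let $W$ support $x$.
\begin{enumerate}[(1)]
\item If $\rho*x=0$ for one generic cube $\rho$ of type $(B_1,\ldots,B_s)$, then $I_{B_1}\cdots I_{B_s}$ kills $x$.
\item Let $W\subseteq W'$ and $B_i\subseteq W'$. Then $\prod_i I_{B_i}$ kills $x$ relative to $W'$ if and only if $\prod_i I_{B_i\cap W}$ kills $x$ relative to $W$.
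\end{enumerate}
\end{lem}
\begin{proof}
By (W1), the hypothesis of (1) implies that $\rho'*_fx=0$ for every $f$ and every generic cube $\rho'$ of this type whose images span a subspace fresh for $f(W)$. Let $E$ be fresh for $W$. The ideal $(I_{B_1}\cdots I_{B_s})(E)$ is spanned by the elements $[\varphi_0]\prod_i([\varphi_i]-1)$ with $\varphi_i|_{B_i}=0$ for $i\geq1$. Choose a generic cube $\prod_i([\chi_i]-1)$ of the same type, with values in a subspace $E'$ that is fresh for $W+E$. Substituting
\[
[\varphi_i]-1=([\varphi_i+\chi_i]-1)-[\varphi_i]([\chi_i]-1),
\]
we obtain a signed sum of terms $[\varphi]\prod_i([\chi_i']-1)$, where $\varphi\in\Hom(W,E)$ and $\chi'_i\in\{\chi_i,\varphi_i+\chi_i\}$. Projecting to $E'$, we see that each of these cubes is generic, and that its images span a subspace fresh for $(\iota+\varphi)(W)$. Hence each term annihilates $x$, and (1) follows.

For (2), let $E$ be fresh for $W'$. Restriction maps the first ideal onto the second by \eqref{eq:ideals}, and it does not change $\rho*x$ by \eqref{eq:rules}. This gives one implication. The other follows from (1), since a generic cube can be chosen with values in such an $E$.
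\end{proof}

\begin{lem}\label{lem:separate}
Let $C_1,\ldots,C_r$, with $r\geq 1$, be the $n$-dimensional subspaces of $W$, and set $J_{C_i}:=\prod_{l\neq i}I_{C_l}$. For every $m\geq1$, the ideal $\sum_iJ_{C_i}^m$ contains a product of ideals $I_D$ with $\dim D<n$.
\end{lem}
\begin{proof}
Let $\fd:=\prod_{a<b}I_{C_a\cap C_b}=\prod_{a<b}(I_{C_a}+I_{C_b})$. Each term in the expansion of this product selects one index from every pair, and so it omits at most one index. Thus $\fd\subseteq\sum_iJ_{C_i}$, and $\fd^{rm}\subseteq\sum_iJ_{C_i}^m$.
\end{proof}

\subsection{The level filtration}

\begin{defin}
Let $W$ support $x$. The \emph{level} of $x$ is the least $n\geq-1$ such that $x$ is killed by a product of ideals $I_B$ with $\dim B\leq n$. The level of a module is the supremum of the levels of its vectors. We denote by $\bbT_G^{\leq n}$ the full subcategory of $\bbT_G$ consisting of the modules of level at most $n$.
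\end{defin}

The level does not depend on $W$, by Lemma~\ref{lem:generic}(2). It is at most $\dim W$, since $I_W=0$. The empty product is the unit ideal, so only the zero vector has level $-1$.

\begin{prop}\label{prop:localizing}
The vectors of level at most $n$ in a module form a submodule, and $\bbT_G^{\leq n}$ is a localizing subcategory of $\bbT_G$.
\end{prop}
\begin{proof}
The level is $G$-invariant. If two vectors with a common support are killed by $\fb$ and $\fb'$, then their linear combinations are killed by $\fb\fb'$. This proves the first claim. Closure under subquotients and direct sums is clear.

Now suppose that $M'\subseteq M$ and $M/M'$ have level at most $n$, and let $x\in M$ be supported by $W$. There is a generic cube $\rho\in R_W(E)$ of type $(B_1,\ldots,B_s)$, with $\dim B_i\leq n$, such that $y:=\rho*x$ lies in $M'$. The vector $y$ is supported by $W\oplus E$, and it is killed by some product $I_{C_1}\cdots I_{C_t}$ with $C_i\subseteq W\oplus E$ and $\dim C_i\leq n$. Let $B'_i$ be the projection of $C_i$ to $W$. Choose a generic cube $\rho'\in R_W(E')$ of type $(B'_1,\ldots,B'_t)$, where $E'$ is fresh for $W\oplus E$. Extending its maps by zero on $E$, we get a cube of type $(C_1,\ldots,C_t)$, and so
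\[
0=\rho'*y=(\rho'\rho)*x.
\]
Since $\rho'\rho$ is a generic cube, Lemma~\ref{lem:generic} shows that $x$ has level at most $n$.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Modules of tensor fields}\label{sec:fields}
%%%%%%%%%%%%%%%%

In this section, we study modules that are induced from stabilizers of subspaces.

\begin{defin}\label{def:fields}
An object of $\cF_n$ is a module $X\in\bbT_G$ together with a decomposition $X=\bigoplus_CX_C$, indexed by the $n$-dimensional subspaces of $V$, such that:
\begin{enumerate}[(1)]
\item $gX_C=X_{gC}$ for all $g\in G$;
\item every $x\in X_C$ is killed by a power of $I_C$, relative to a support that contains $C$.
\end{enumerate}
Morphisms in $\cF_n$ preserve the decompositions. We write $\omega X\in\bbT_G$ for the underlying module of $X$, and we call it a \emph{module of tensor fields}.
\end{defin}

By Lemma~\ref{lem:generic}(2), condition (2) does not depend on the support. The category $\cF_n$ is abelian and has direct sums, and $\omega:\cF_n\to\bbT_G^{\leq n}$ is exact and preserves direct sums. There are finitely many orbits of $n$-dimensional subspaces $C$, and $\omega X$ is the sum over these orbits of the modules induced from $X_C$. So $\omega X$ is the space of finitely supported sections of a homogeneous bundle on the Grassmannian. Condition (2) says that the stabilizer of $C$ acts polynomially on the fiber.

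\begin{example}\label{ex:PW}
Let $n=\dim W$, and decompose $P_W$ according to the image $f(W)$ of an embedding $f$. Since $I_W=0$, we obtain an object of $\cF_n$. \hfill $\bigcirc$
\end{example}

\begin{lem}\label{lem:pure}
Let $X\in\cF_n$, and let $y=\sum_Cy_C\in\omega X$ be supported by $W$.
\begin{enumerate}[(1)]
\item If $y_C\neq0$, then $C\subseteq W$ and $W$ supports $y_C$.
\item If $y\neq0$, then $y$ has level exactly $n$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $G_W$ permutes the finitely many $C$ with $y_C\neq0$. If $C\not\subseteq W$, then the orbit of $C$ under $G_W$ is infinite, as one sees by translating $W+C$ by maps that vanish on $W$ and take values in distant fresh subspaces. This proves (1).

For (2), choose $B$ with $y_B\neq0$. Let $\rho=\prod_i([\chi_i]-1)$ be a generic cube whose kernels have dimension less than $n$, and put $\chi_S:=\sum_{i\in S}\chi_i$. If $(\iota+\chi_S)(C)=B$ for some $C\subseteq W$, then $C=B$ and $\chi_S|_B=0$. No $\chi_i$ vanishes on $B$, and their images are independent, so $S=\emptyset$. Hence the $B$-component of $\rho*y$ is $\pm y_B\neq0$.
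\end{proof}

\begin{prop}\label{prop:finite}
Every finitely generated object of $\cF_n$ has finite length in $\cF_n$.
\end{prop}
\begin{proof}
We may assume that $X$ is generated by one vector of $X_B$. A subobject of $X$ is determined by its $B$-component, and $G_B$ has finite index in the stabilizer of $B$. So it suffices to show that $kG_B\cdot x$ has finite length over $G_B$ for every $x\in X_B$.

Choose a support $W$ of $x$ with $B\subseteq W\subseteq V_c$, and choose $j\geq1$ such that $I_B^j$ kills $x$. The module $kG_B\cdot x$ is spanned by the vectors $f\cdot x$ with $f\in\Emb(W)$ and $f|_B=\iota|_B$. For such an $f$, let $f_i:W\to H_i$ be its components, and let $\Sigma(f):=\{i>c\mid f_i\neq0\}$. Note that $f_i|_B=0$ for $i>c$. The forms of the given type on $W$ make up a finite group of exponent dividing $p$. Let $r$ be its order.

Suppose that $|\Sigma(f)|\geq\dim W+jpr$. Choose $T\subseteq\Sigma(f)$ with $|T|\leq\dim W$ such that $\sum_{i\leq c}f_i+\sum_{i\in T}f_i$ is injective. Among the indices in $\Sigma(f)\setminus T$, there are $jp$ for which the maps $f_i$ pull the form back to the same form on $W$. Divide them into $j$ blocks of size $p$, and let $\varphi_t$ be the sum of the $f_i$ in the $t$th block. Then $\varphi_t$ pulls the form back to zero. It follows that $f':=f-\sum_t\varphi_t$ is an embedding, and that $\sum_t\varphi_t(W)$ is fresh for $f'(W)$. The relation
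\[
\prod_{t=1}^j([\varphi_t]-1)*_{f'}x=0
\]
expresses $f\cdot x$ through vectors $h\cdot x$ with $h|_B=\iota|_B$ and $|\Sigma(h)|<|\Sigma(f)|$.

Therefore $kG_B\cdot x$ is spanned by the $f\cdot x$ with $|\Sigma(f)|<\dim W+jpr$. The finitary symmetric group that permutes the planes $H_i$, $i>c$, lies in $G_B$ and has finitely many orbits on these $f$. Over this group, $kG_B\cdot x$ is thus a quotient of a finite direct sum of the modules in Theorem~\ref{th:sym}, and the claim follows.
\end{proof}

\begin{prop}\label{prop:submodules}
Let $X\in\cF_n$, and let $N$ be a submodule of $\omega X$. Let $Y\subseteq X$ be the subobject generated by the components of the vectors of $N$. Then $N\subseteq\omega Y$, and $\omega Y/N$ has level at most $n-1$.
\end{prop}
\begin{proof}
Let $y\in N$ be supported by $W$, and let $y_B$ be a nonzero component. By Lemma~\ref{lem:pure}, we can choose $j\geq1$ such that $I_C^j$ kills $y_C$ for every $n$-dimensional $C\subseteq W$. In the notation of Lemma~\ref{lem:separate}, the ideal $J_B^j$ kills $y_C$ for all $C\neq B$. Hence $\rho*y_B=\rho*y\in N$ for $\rho\in J_B^j$. For $C\neq B$ we have $J_C^j\subseteq I_B^j$, and so $J_C^j$ kills $y_B$. Thus $\sum_CJ_C^j$ kills the class of $y_B$ modulo $N$. This class has level at most $n-1$ by Lemma~\ref{lem:separate}, and such classes generate $\omega Y/N$.
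\end{proof}

%%%%%%%%%%%%%%%%
\section{The Krull filtration of $\bbT_G$}\label{sec:krull}
%%%%%%%%%%%%%%%%

The \emph{Krull filtration} of a Grothendieck category is defined as follows. Let $\cK_{-1}:=0$. For $n\geq0$, let $\cK_n$ be the smallest localizing subcategory that contains $\cK_{n-1}$ and all objects that become simple modulo $\cK_{n-1}$. The \emph{Krull dimension} of an object is the least $n$ for which it lies in $\cK_n$. It depends only on the lattice of subobjects.

We first prove that, up to lower level, every module is built from tensor fields.

\begin{prop}\label{prop:structure}
Let $n\geq0$, and let $M\in\bbT_G^{\leq n}$ be cyclic. There is a submodule $M'\subseteq M$ of level at most $n-1$ such that $M/M'$ is a subquotient of $\omega X$, for some $X\in\cF_n$ of finite length.
\end{prop}
\begin{proof}
Let $x$ be a generator of $M$, supported by a subspace $W$ with $\dim W\geq n$. Let $\fa$ be the product of the ideals $I_B$ over all $B\subseteq W$ with $\dim B\leq n$, and choose $j\geq1$ such that $\fa^j$ kills $x$. We have a surjection $\mu:P_W\to M$ given by $\mu([f])=f\cdot x$.

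For an $n$-dimensional $B\subseteq W$, let $K_B\subseteq P_W$ be the submodule spanned by the vectors
\begin{equation}\label{eq:cube}
\prod_{t=1}^j([\varphi_t]-1)*_f[\iota],
\end{equation}
where $f\in\Emb(W)$, the subspace $E_0$ is fresh for $f(W)$, and $\varphi_t\in\Hom(W,E_0)$ vanishes on $B$. All embeddings that occur in \eqref{eq:cube} agree on $B$. Decomposing $P_W$ according to $f(B)$, we see that $P_W/K_B=\omega X^B$ for a cyclic object $X^B$ of $\cF_n$. Set
\[
X:=\bigoplus_BX^B,\qquad K:=\bigcap_BK_B,\qquad M':=\mu(K).
\]
Then $X$ has finite length by Proposition~\ref{prop:finite}, and $M/M'$ is a quotient of $P_W/K\subseteq\omega X$. It remains to show that $y:=\mu(z)$ has level at most $n-1$ for every $z\in K$.

For each $B$, write $z$ as a linear combination of vectors \eqref{eq:cube}. Choose $W'\supseteq W$ containing all the subspaces $f(W)+E_0$ that occur. Then $W'$ supports $y$. For an $n$-dimensional $C\subseteq W'$, let $\fb_C$ be the product of the ideals $I_{C'}$ over all $C'\subseteq W'$ with $\dim C'\leq n$ and $C'\neq C$. We claim that
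\begin{equation}\label{eq:claim}
\fb_C^{\,j(j+1)}\text{ kills }y.
\end{equation}
This suffices. Indeed, $\fb_C$ is the product of $J_C$ with all the $I_D$ for which $\dim D<n$, so by Lemma~\ref{lem:separate} the sum of the ideals in \eqref{eq:claim} contains a product of such $I_D$.

To prove \eqref{eq:claim}, let $E$ be fresh for $W'$, and let $\rho=\rho_0\rho_1\cdots\rho_j$ with $\rho_i\in\fb_C^j(E)$. If $f(W)\subseteq W'$ does not contain $C$, then $f^*\rho\in\fa^j$ by \eqref{eq:ideals}, and so $\rho*(f\cdot x)=0$. The remaining terms of $z$ are grouped according to the subspace $B=f^{-1}(C)$, and each group is a linear combination of vectors \eqref{eq:cube} with $f(B)=C$. So we only need to show that $\rho$ annihilates the image under $\mu$ of one such vector.

Fix $B$, $f$, $E_0$ and $\varphi_1,\ldots,\varphi_j$ accordingly. The subspace $E_0\oplus E$ is fresh for $f(W)$. Let $R:=R_W(E_0\oplus E)$, and let $A$ be the group of maps $W\to E_0$ that vanish on $B$. For a function $a:A\to R$, put $(\partial_\varphi a)(\varphi'):=a(\varphi'+\varphi)-a(\varphi')$. By \eqref{eq:rules}, the vector that we need to compute is
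\begin{equation}\label{eq:difference}
\big((\partial_{\varphi_1}\cdots\partial_{\varphi_j}a)(0)\big)*_fx,\qquad\text{where } a(\varphi):=[\varphi]\,a_0(\varphi)\cdots a_j(\varphi),\quad a_i(\varphi):=(f+\varphi)^*\rho_i.
\end{equation}
We make two observations about the factors of $a$.
\begin{enumerate}[(i)]
\item Every $r$-fold difference of $a_i$, or of $\varphi\mapsto[\varphi]$, takes values in $I_B^r$. Indeed, $a_i$ is a linear combination of functions $\varphi\mapsto[\psi f][\psi\varphi]$ with $\psi\in\Hom(W',E)$, and $\psi\varphi$ vanishes on $B$.
\item Every value of $a_i$ lies in $J^j$, where $J$ is the product of the factors of $\fa$ other than $I_B$. Indeed, $f+\varphi$ embeds $W$ in $W'$ and maps $B$ onto $C$.
\end{enumerate}
Now expand $\partial_{\varphi_1}\cdots\partial_{\varphi_j}a$ by the Leibniz rule
\[
\partial_\varphi(bb')=(\partial_\varphi b)\,b'(\,\cdot+\varphi)+b\,\partial_\varphi b'.
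\]
In each term, the $j$ differences are distributed among translates of the factors of $a$. At least one of the $j+1$ functions $a_i$ receives no difference, and it contributes an element of $J^j$ by (ii). The other factors together contribute an element of $I_B^j$ by (i). So each term lies in $J^jI_B^j=\fa^j$, and \eqref{eq:difference} is zero.
\end{proof}

\begin{theo}\label{theo:layers}
For every $n\geq0$, the functor $\omega$ induces an equivalence
\[
\cF_n\cong\bbT_G^{\leq n}/\bbT_G^{\leq n-1}.
\]
Every finitely generated module of level at most $n$ has finite length in this quotient.
\end{theo}
\begin{proof}
Let $\bar\omega$ be the induced functor. It is exact and preserves direct sums. By Lemma~\ref{lem:pure}(2), it sends nonzero objects to nonzero objects. Hence it is faithful and reflects isomorphisms. By Proposition~\ref{prop:submodules}, every subobject of $\bar\omega X$ has the form $\bar\omega Y$ with $Y\subseteq X$. Therefore the essential image of $\bar\omega$ is closed under subquotients.

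To see that $\bar\omega$ is full, let $\alpha:\bar\omega X\to\bar\omega X'$ be a morphism. Its graph is $\bar\omega Y$ for some $Y\subseteq X\oplus X'$. The projection $Y\to X$ becomes an isomorphism under $\bar\omega$, so it is an isomorphism, and $\alpha$ is induced by $X\cong Y\to X'$.

By Proposition~\ref{prop:structure}, every cyclic module in $\bbT_G^{\leq n}$ becomes isomorphic to $\bar\omega X$ for some $X$ of finite length. Since every module is a quotient of a direct sum of cyclic submodules, $\bar\omega$ is essentially surjective, and the last claim holds.
\end{proof}

Theorem~\ref{theo:layers} bounds the Krull dimension from above by the level. For the opposite bound we must construct quotients of lower level. We do this by restricting a tensor field to a big cell and evaluating at its origin.

\begin{prop}\label{prop:lower}
Let $n\geq1$, let $X\in\cF_n$, and let $y\in\omega X$ be nonzero. Then $kG\cdot y$ has a submodule $N$ of level $n$ such that $kG\cdot y/N$ has level $n-1$.
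\end{prop}
\begin{proof}
Let $W$ support $y$, and choose $e\geq1$ such that $I_C^e$ kills $y_C$ for all $C$. Fix $B$ with $y_B\neq0$, a subspace $D\subseteq B$ of dimension $n-1$, and a linear functional $\xi$ on $X_B$ with $\xi(y_B)\neq0$. By (W3), there is a totally isotropic $L$ with $V=B\oplus L^\perp$. Choose $c$ with $W+L\subseteq V_c$, and let $\pr:V\to V_c$ be the orthogonal projection.

Let $U_L\subseteq G$ be the unipotent radical of the stabilizer of $L$. It consists of the finitary isometries that act trivially on $L$ and on $L^\perp/L$. The stabilizer of $B$ in $U_L$ is trivial. Indeed, $u\in U_L$ acts trivially on $V/L^\perp$, so $uB=B$ implies that $u$ fixes $B$ pointwise. Then for $v\in L^\perp$, the vector $uv-v\in L$ is orthogonal to $B\oplus L^\perp$, and hence is zero. We can therefore define a $U_L$-invariant functional $\theta_0$ on $\omega X$ by setting $\theta_0(ux):=\xi(x)$ for $u\in U_L$ and $x\in X_B$, and $\theta_0(X_C):=0$ for $C\notin U_LB$. Define
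\[
\theta(m):=\sum_{C\supseteq D,\ \pr(C)=B}\theta_0(m_C),\qquad m\in\omega X.
\]
Let $\fa$ be the product of the ideals $I_{D'}$ over all $D'\subseteq W$ with $\dim D'\leq n-1$.

\emph{Step 1.} We show that $\theta(\fa^e(E)*_fy)=0$ whenever $E$ is fresh for $f(W)$ and orthogonal to $V_c$. Fix an $n$-dimensional $C\subseteq W$, and consider the function
\[
a(\varphi):=\theta((f+\varphi)\cdot y_C),\qquad \varphi\in\Hom(W,E).
\]
Since $\pr\circ(f+\varphi)=\pr\circ f$, this function is zero unless $\pr\circ f$ maps $C$ isomorphically onto $B$. Assume that it does, and let $D'\subseteq C$ be the preimage of $D$. The condition $(f+\varphi)(C)\supseteq D$ is equivalent to $(f+\varphi)(D')=D$, so it depends only on $\varphi|_{D'}$. Thus $a$ is the product of a function of $\varphi|_{D'}$ with
\[
b(\varphi):=\theta_0((f+\varphi)\cdot y_C).
\]

We have $V=f(C)\oplus L^\perp$, because $V_c^\perp\subseteq L^\perp$. Let $\psi=\psi_\varphi:V\to E$ be the linear map that vanishes on $L^\perp$ and satisfies $\psi f|_C=\varphi|_C$. Its adjoint $\psi^*$ takes values in $L$ and vanishes on $E^\perp$. Since $L+E$ is totally isotropic, the map $u:=1+\psi-\psi^*$ is an isometry, and it lies in $U_L$. Moreover, $\psi(E)=0$ and $f(W)+E\subseteq E^\perp$, so $u\circ(f+\varphi-\psi f)=f+\varphi$. Hence
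\[
b(\varphi)=\theta_0\big((f+\varphi-\psi_\varphi f)\cdot y_C\big).
\]
The map $\varphi\mapsto\varphi-\psi_\varphi f$ is additive, and its values vanish on $C$. As $I_C^e$ kills $y_C$, all $e$-fold differences of $b$ are zero. So all $e$-fold differences of $a$ in directions that vanish on $D'$ are zero. This means that $\theta(I_{D'}^e(E)*_fy_C)=0$, and Step 1 follows.

\emph{Step 2.} Let $r:=|\Hom(W,V_c)|$, and let $N$ be the span of the spaces $\fa^{re}(E)*_fy$, for all $f\in\Emb(W)$ and all $E$ fresh for $f(W)$. This is a submodule of $kG\cdot y$, and we show that $\theta(N)=0$. Given $f$ and $E$, put $E_0:=E\cap V_c^\perp$. Since $E/E_0$ embeds in $V_c$, the $p$-group $\Hom(W/D',E/E_0)$ has order at most $r$. Hence $I_{D'}(E)^r\subseteq I_{D'}(E_0)R_W(E)$, and
\[
\fa^{re}(E)\subseteq\fa^e(E_0)R_W(E).
\]
By \eqref{eq:rules}, the claim now follows from Step 1, applied to $E_0$ and the embeddings $f+\varphi$.

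\emph{Step 3.} Let $\rho=\prod_i([\chi_i]-1)$ be a generic cube whose kernels have dimension at most $n-2$, with values in a subspace fresh for $V_c$. Suppose that $C\subseteq W$, and that $(\iota+\chi_S)(C)$ projects onto $B$ and contains $D$. Then $C=B$ and $\chi_S|_D=0$, which forces $S=\emptyset$. So $\theta(\rho*y)=\pm\xi(y_B)\neq0$, and $\rho*y\notin N$.

By Step 3, the class of $y$ modulo $N$ has level at least $n-1$. By the definition of $N$, it has level at most $n-1$. Since $y$ has level $n$, we have $N\neq0$, and so $N$ has level $n$ by Lemma~\ref{lem:pure}(2).
\end{proof}

\begin{theo}\label{theo:krull}
The Krull filtration of $\bbT_G$ is given by $\cK_n=\bbT_G^{\leq n}$. Consequently, the Krull dimension of a finitely generated module is its level, and $\omega$ induces an equivalence $\cF_n\cong\cK_n/\cK_{n-1}$.
\end{theo}
\begin{proof}
We use induction on $n$, the case $n=-1$ being trivial. By Theorem~\ref{theo:layers} and the induction hypothesis, every finitely generated module of level at most $n$ has finite length modulo $\cK_{n-1}$. Thus $\bbT_G^{\leq n}\subseteq\cK_n$.

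Conversely, let $M$ be simple modulo $\cK_{n-1}$. By Proposition~\ref{prop:localizing}, it suffices to show that $M$ has level at most $n$. Suppose that some $x\in M$ has level $m>n$. By Theorem~\ref{theo:layers}, the module $kG\cdot x$ is isomorphic modulo $\bbT_G^{\leq m-1}$ to $\omega X$, for some nonzero $X\in\cF_m$. Since $\omega X$ has no nonzero submodule of level less than $m$, this isomorphism is represented by a nonzero homomorphism from a submodule of $kG\cdot x$ to $\omega X$. So $M$ has a subquotient $kG\cdot y$ with $0\neq y\in\omega X$. By Proposition~\ref{prop:lower}, this subquotient is an extension of two modules of levels $m-1\geq n$ and $m$. Neither of them lies in $\cK_{n-1}$, which contradicts the simplicity of $M$ modulo $\cK_{n-1}$.
\end{proof}

\begin{cor}\label{cor:PW}
The permutation module $P_W$ has Krull dimension $\dim W$. A finitely generated module in $\bbT_G$ has finite length if and only if it has level at most $0$.
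\end{cor}
\begin{proof}
The first claim follows from Example~\ref{ex:PW}, Lemma~\ref{lem:pure} and Theorem~\ref{theo:krull}. The second is the case $n=0$ of Theorems~\ref{theo:layers} and~\ref{theo:krull}.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Simple modules in $\bbT_G$}\label{sec:simples}
%%%%%%%%%%%%%%%%

In this section, we classify the simple objects of $\bbT_G$. They have level $0$ by Corollary~\ref{cor:PW}, and so the argument of the longest nonzero product from \cite{CH22} becomes available.

\begin{prop}\label{prop:invariants}
If $M\in\bbT_G$ has level $0$, then $M^{G_E}\neq0$ for some totally isotropic subspace $E$.
\end{prop}
\begin{proof}
Let $x\in M$ be a nonzero vector supported by $W$. Let $s\geq0$ be the largest integer such that $I_0^s$ does not kill $x$, where $I_0$ is the ideal attached to the zero subspace. Choose $E$ fresh for $W$ and $\rho\in I_0^s(E)$ such that $y:=\rho*x\neq0$.

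Let $\Omega$ be the set of $f\in\Emb(W)$ such that $E$ is fresh for $f(W)$, and put $y_f:=\rho*_fx$ for $f\in\Omega$. If the image of a linear map $\varphi:W\to V$ is fresh for $f(W)\oplus E$, then the maximality of $s$ gives
\begin{equation}\label{eq:move}
y_{f+\varphi}-y_f=\big(([\varphi]-1)\rho\big)*_fx=0.
\end{equation}

Let $f_1,f_2\in\Omega$, and choose $c$ with $E+f_1(W)+f_2(W)\subseteq V_c$. By (W2), there are $c'>c$, an embedding $h:W\to V_{c'}\cap V_c^\perp$, and an injective linear map $h':W\to V_{c'}^\perp$ that changes the sign of the form. The image of $h+h'$ is fresh for $f_i(W)\oplus E$, and the image of $f_i+h'$ is fresh for $h(W)\oplus E$. Applying \eqref{eq:move} twice, we get
\[
y_{f_i}=y_{f_i+h+h'}=y_h\qquad(i=1,2).
\]
So $y_f$ does not depend on $f\in\Omega$. For $g\in G_E$, we conclude that $gy=y_{g|_W}=y$.
\end{proof}

Let $E_i:=\K e_1\oplus\cdots\oplus\K e_i$. The stabilizer of the flag $E_1\subset\cdots\subset E_d$ is a Borel subgroup of $G(d)$. Let $U(d)$ be its unipotent radical, and set $U:=\bigcup_dU(d)$. In the linear type, this choice corresponds to the order $1\prec3\prec\cdots\prec4\prec2$ used in \cite{CH22}. For $g\in G$, consider the minors
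\[
\Delta_i(g):=\det\big(\langle ge_s,e_{-t}\rangle\big)_{1\leq s,t\leq i}\in\K.
\]

\begin{defin}
A \emph{weight} is a sequence $\kappa=(\kappa_1,\kappa_2,\ldots)$ of multiplicative maps $\kappa_i:\K\to k$ with $\kappa_i(1)=1$, almost all of which are identically $1$. It has \emph{length at most $a$} if $\kappa_i=1$ for all $i>a$. We set
\[
\xi_\kappa(g):=\prod_{i\geq1}\kappa_i(\Delta_i(g)),
\]
and we let $L_\kappa$ be the $G$-module spanned by the right translates of the function $\xi_\kappa:G\to k$.
\end{defin}

\begin{rem}
Suppose that $\K$ is a field, and embed it in $k$. Then $\kappa_i(t)=t^{m_i}$ for a unique $m_i$ with $0\leq m_i\leq|\K|-1$, where $0^0=1$. Writing $m_i=\lambda_i-\lambda_{i+1}$, we identify weights with $|\K|$-restricted partitions $\lambda$. In the linear type, $\kappa_i$ is a product of two such maps, one for each factor of $\K$. So weights are pairs of $q$-restricted partitions.
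\end{rem}

\begin{lem}\label{lem:finite}
Let $d\geq a+2$. The simple $G(d)$-modules that contain a nonzero vector fixed by $G(d)\cap G_{E_a}$ are the spans of the right translates of the functions $\xi_\kappa|_{G(d)}$, where $\kappa$ has length at most $a$. In such a module, the $U(d)$-fixed vectors form the line spanned by $\xi_\kappa|_{G(d)}$. The stabilizer of this line and its character determine $\kappa$.
\end{lem}
\begin{proof}
Let $Q$ be the stabilizer of $E_a$ in $G(d)$. The group $Q':=G(d)\cap G_{E_a}$ is normal in $Q$ and contains $U_Q$. By Theorem~\ref{th:finite}(3), the module $L(P,\chi)$ has a nonzero $Q'$-fixed vector if and only if $Q'$ fixes $\xi_{P,\chi}$. This means that $P\supseteq Q'$ and $\chi|_{Q'}=1$.

Such a $P$ is the stabilizer of a collection of subspaces $\epsilon E_i$, where $i\leq a$ and $\epsilon$ is a primitive idempotent of $\K$. The character $\chi$ is uniquely a product of characters of the corresponding minors $\epsilon\Delta_i$, and the set $U_{G(d)}^-P$ is the locus where these minors are nonzero. Extend these characters to multiplicative maps $\epsilon\K\to k$ by sending $0$ to $0$, and use the constant map $1$ for all other pairs $(i,\epsilon)$. This gives a bijection between the pairs $(P,\chi)$ in question and the weights of length at most $a$, under which $\xi_{P,\chi}=\xi_\kappa|_{G(d)}$. The remaining claims follow from Theorem~\ref{th:finite}(2).
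\end{proof}

\begin{theo}\label{theo:simples}
The modules $L_\kappa$ are simple and pairwise non-isomorphic, and every simple object of $\bbT_G$ is isomorphic to one of them. Moreover, $L_\kappa^U=k\xi_\kappa$.
\end{theo}
\begin{proof}
We first note that every module $M$ of level $0$ contains a nonzero vector fixed by both $U$ and $G_{E_a}$, for some $a$. Indeed, $M^{G_{E_a}}\neq0$ for some $a$, by Proposition~\ref{prop:invariants} and (W1). The group $U$ acts on this space through the unitriangular subgroup of $\GL_a(\K)$, which is a finite $p$-group.

Let $\kappa$ have length at most $a$. Then $E_a$ supports $\xi_\kappa$, so $L_\kappa\in\bbT_G$. For $g\in G$ and $f\in\Emb(E_a)$, the value $(f\cdot\xi_\kappa)(g)$ depends only on the matrix $(\langle gf(e_s),e_{-t}\rangle)_{s,t\leq a}$. This matrix is an additive function of $f$, with values in a $p$-group of order $r:=|\K|^{a^2}$. Hence $I_0^r$ kills $\xi_\kappa$, and $L_\kappa$ has level $0$.

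The vector $\xi_\kappa$ is fixed by $U$. If $z\in L_\kappa^U$, then Lemma~\ref{lem:finite} gives $z|_{G(d)}=z(1)\xi_\kappa|_{G(d)}$ for all large $d$. So $L_\kappa^U=k\xi_\kappa$. By the first paragraph, every nonzero submodule of $L_\kappa$ contains $\xi_\kappa$, and thus $L_\kappa$ is simple. The stabilizer of the line $L_\kappa^U$ and its character are invariants of $L_\kappa$. Their restrictions to $G(d)$, for large $d$, are the pair $(P,\chi)$ of Lemma~\ref{lem:finite}, and so they determine $\kappa$.

Finally, let $M\in\bbT_G$ be simple. It has level $0$, so it contains a nonzero vector $y$ fixed by $U$ and $G_{E_a}$. For each $d\geq a+2$, choose a simple quotient of $kG(d)\cdot y$. The image of $y$ is nonzero, and by Lemma~\ref{lem:finite} we may identify it with $\xi_\kappa|_{G(d)}$ for some $\kappa$ of length at most $a$. There are finitely many such weights, so one $\kappa$ occurs for infinitely many $d$. If $\gamma\in kG$ annihilates $y$, then $\gamma\xi_\kappa$ vanishes on $G(d)$ for infinitely many $d$, and hence on $G$. Therefore $y\mapsto\xi_\kappa$ defines a surjection $M\to L_\kappa$, which is an isomorphism.
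\end{proof}

%%%%%%%%%%%%%%%%
\section{$\VI$-modules, $\VIC$-modules and $\SI$-modules}\label{sec:VI}
%%%%%%%%%%%%%%%%

Let $\cC$ be one of the categories $\VI$, $\VIC$, $\SI$ over $\F_q$ \cite{PS17}. Up to equivalence, its morphisms are the embeddings between the following subspaces of $V$:
\begin{itemize}
\item for $\VI$, the subspaces of $V^+$ in the linear type;
\item for $\VIC$, the nondegenerate subspaces in the linear type;
\item for $\SI$, the nondegenerate subspaces in the symplectic type.
\end{itemize}
A $\cC$-module is a functor $F$ from $\cC$ to $k$-vector spaces. It is \emph{torsion} if each of its elements is annihilated by some morphism. We set $\Phi(F):=\varinjlim F(W)$, where the limit is taken over the inclusions between the subspaces listed above. This is a module in $\bbT_G$.

\begin{cor}\label{cor:VI}\leavevmode
\begin{enumerate}[(1)]
\item A finitely generated $\cC$-module $F$ that is not torsion has Krull dimension $\ell+1$, where $\ell$ is the level of $\Phi(F)$. Modulo torsion, it has Krull dimension $\ell$.
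\item The principal projective $\VI$-module at $\F_q^n$ has Krull dimension $n+1$. The principal projective $\VIC$-module at $\F_q^n$ and the principal projective $\SI$-module at $\F_q^{2n}$ have Krull dimension $2n+1$.
\item The simple objects in the category of $\cC$-modules modulo torsion are parameterized by $q$-restricted partitions for $\VI$ and $\SI$, and by pairs of $q$-restricted partitions for $\VIC$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\bbT'\subseteq\bbT_G$ consist of the modules in which every vector is supported by an object of $\cC$. This subcategory is closed under subquotients and direct sums, so Krull dimension is the same in $\bbT'$ and in $\bbT_G$. For $\VIC$ and $\SI$ we have $\bbT'=\bbT_G$. The functor $\Phi$ is exact, takes values in $\bbT'$, and annihilates exactly the torsion modules. Its right adjoint sends $M$ to the functor $W\mapsto M^{G_W}$, and the counit is an isomorphism. So $\Phi$ identifies $\bbT'$ with the category of $\cC$-modules modulo torsion.

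A simple $\cC$-module is concentrated in one dimension, and hence is torsion. Conversely, the automorphisms of an object $W'$ act transitively on the morphisms $W\to W'$, so a torsion element generates a finite-dimensional submodule. Thus the torsion modules form the term $\cK_0$ of the Krull filtration of $\cC$-modules, and (1) follows from Theorem~\ref{theo:krull}.

The principal projective at $W$ is sent by $\Phi$ to $P_W$. In the three cases of (2), the subspace $W$ has length $n$, $2n$ and $2n$ over $\K$. So (2) follows from (1) and Corollary~\ref{cor:PW}.

For $\VIC$ and $\SI$, part (3) is Theorem~\ref{theo:simples}. For $\VI$, write $V^+=\epsilon V$ with $\epsilon\in\K$ idempotent. If every $\kappa_i$ factors through $\epsilon\K$, then $\xi_\kappa$ is supported by some $\epsilon E_a$, and $L_\kappa\in\bbT'$. Conversely, suppose that $L_\kappa\in\bbT'$. Then $G_{\epsilon E_a}$ has nonzero fixed vectors in $L_\kappa$ for some $a$, and $U$ acts on them through a finite $p$-group. Hence $G_{\epsilon E_a}$ fixes $\xi_\kappa$. This group stabilizes none of the subspaces $(1-\epsilon)E_i$, so by the proof of Lemma~\ref{lem:finite} every $\kappa_i$ factors through $\epsilon\K$.
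\end{proof}

\end{document}
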